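\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{MatchLem}{Matching Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem*{define*}{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Conj}{\operatorname{Conj}}
\newcommand{\Rat}{\operatorname{Rat}}
\newcommand{\Hom}{\operatorname{Hom}}
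\newcommand{\mk}{\operatorname{mk}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}

\title[Rational functions and their functional graphs]{Recovering a rational function from its functional graphs modulo primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\phi$ and $\psi$ be rational functions of degree at least~$2$ over a number field $K$. Suppose that, modulo a set of primes of density one, they define isomorphic directed graphs on the projective line over the residue field. We show that if $\phi$ is not postcritically finite, then suitable iterates of $\phi$ and $\psi$ are quotients of a single rational function by maps of equal degree. This is a dynamical analogue of the isogeny theorem of Faltings, and it is unconditional.

We deduce that $\phi$ and $\psi$ are conjugate over $K$ if, in addition, $\phi$ is a polynomial with trivial automorphism group or lies in a certain Zariski open set of rational functions. The proof recovers part of the Galois action on periodic points from ramification in their preimage trees, and then recovers multipliers from wild ramification.
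\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field, and let $\phi\in K(z)$ be a rational function of degree $d\geq2$, with iterates $\phi^n$. At each prime $v$ of good reduction, $\phi$ acts on the finite set $\PP^1(\FF_v)$. The \textbf{functional graph} of $\phi$ at $v$ has this set as its vertices and an arrow from each point to its image. We regard it as an unlabeled directed graph.

For a second function $\psi\in K(z)$, Faber, Manes, and Viray \cite{FMV} studied the scheme $\Conj_{\phi,\psi}$ of automorphisms $s$ of $\PP^1$ with $s\circ\phi=\psi\circ s$, and the group scheme $\Aut_\phi=\Conj_{\phi,\phi}$. They computed $\Conj_{\phi,\psi}(K)$ from its reductions, and they used the behavior of fixed points and their preimages modulo $v$ as a quick certificate that it is empty. We consider two questions in the converse direction.
\begin{enumerate}
\item If the functional graphs do not tell $\phi$ and $\psi$ apart, must the two functions be algebraically related?
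\item When must they be conjugate?
\end{enumerate}

\begin{define*}
Two functions $\phi,\psi\in K(z)$ of degree at least~$2$ are \textbf{indistinguishable} if their functional graphs at $v$ are isomorphic for a set of primes $v$ of upper density one.
\end{define*}

No compatibility is required between the isomorphisms at different primes. The model for question (1) is the theorem of Faltings \cite{Fal} that elliptic curves over $K$ with the same number of points modulo almost every prime are isogenous. Recall that $\phi$ is \textbf{postcritically finite} (PCF) if all of its critical points are preperiodic.

\begin{thm}\label{Thm: Main}
Let $\phi,\psi\in K(z)$ be indistinguishable, and suppose that $\phi$ is not PCF. Then there are an integer $r\geq1$ and nonconstant functions $\eta,A,B\in\Kb(z)$ such that
\[
A\circ\eta=\phi^r\circ A,\qquad B\circ\eta=\psi^r\circ B,\qquad \deg A=\deg B.
\]
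\end{thm}

The first two equations say that $\phi$ and $\psi$ are \emph{intertwined}, which is the usual dynamical substitute for isogeny. The third fails for many intertwined pairs, and it is what allows us to address question (2) for polynomials. Fix an embedding $\Kb\subset\CC$.

\begin{thm}\label{Thm: Conjugacy}
Let $\phi$ and $\psi$ be as in Theorem~\ref{Thm: Main}.
\begin{enumerate}
\item If $\phi$ is a polynomial, then $\phi^r$ and $\psi^r$ are conjugate over $\Kb$ for some $r\geq 1$. If moreover $\Aut_\phi(\Kb)$ is trivial, then $\phi$ and $\psi$ are conjugate over $K$.
\item There is a nonempty Zariski open subset $U_d\subset\Rat_d(\CC)$, depending only on $d$, such that $\phi$ and $\psi$ are conjugate over $K$ whenever $\phi\in U_d$.
\end{enumerate}
\end{thm}

For the functions $\phi$ covered by the two statements about $K$-conjugacy, functional graphs thus give a complete test: if $\Conj_{\phi,\psi}(K)$ is empty, then the graphs differ at a set of primes of positive lower density. We also obtain a finiteness statement with no hypothesis on $\phi$.

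\begin{cor}\label{Cor: Finite}
Let $\phi\in K(z)$ have degree at least~$2$. Apart from flexible Latt\`es maps, the functions $\psi\in K(z)$ indistinguishable from $\phi$ lie in finitely many $\Kb$-conjugacy classes.
\end{cor}

\begin{remark}
Theorem~\ref{Thm: Main} fails for certain Latt\`es maps (\S\ref{Sec: Examples}). The other PCF maps of degree $d$ over $K$ form finitely many $\Kb$-conjugacy classes (see \cite{Ing}), and our method does not apply to them. We also do not know whether indistinguishable functions that are not PCF are always conjugate over $\Kb$.
\end{remark}

Gilbert, Kolesar, Reiter, and Storey \cite{GKRS} conjectured that the graphs of the polynomials $z^2+c$ over $\FF_p$ are pairwise non-isomorphic for odd $p\neq17$; see \cite{KLM} for lower bounds on the number of graphs. The closest precedent for our results is due to Bridy and Garton \cite{BG}. They used Hilbert irreducibility to construct arbitrarily large sets of integers $c$ for which the graphs of $z^d+c$ differ at most primes. Their density is much larger than ours, but their method does not treat a prescribed pair of maps. Peng and Tucker \cite{PT} recently proved an isogeny theorem for polynomials that are not PCF, assuming the $abc$ conjecture and Vojta's conjecture. Their hypothesis is different: a Galois-equivariant isomorphism between one pair of preimage trees. Ji and Xie \cite{JX} showed that a general rational function is determined by its multipliers, and their proof also passes through intertwining.

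A functional graph shows only which points are fixed by an element of $G=\Gal(\Kb/K)$, and not how the other points are moved. We overcome this by using preimage trees to label periodic points. For a periodic point $x$, let $T(x)\subset\PP^1(\Kb)$ be the set of points whose orbit first meets the cycle of $x$ at $x$. It is a tree rooted at $x$, and the \textbf{depth} of a vertex is its distance from the root. If $\gamma\in G$ fixes $x$, then a \textbf{mark} of $\gamma$ is a vertex that is moved by $\gamma$ although its parent is fixed. Let $\mk_x(\gamma)$ be the sequence whose $k$-th term is the number of marks of depth $k$ in $T(x)$.

Throughout, a \emph{place} is a finite place of $\Kb$, and it is \emph{large} if its residue characteristic is sufficiently large. We write $I_\qq\subset G$ for the inertia group at $\qq$, and \emph{period} means exact period. Let $P_N$ be the disjoint union of the sets of points of period $N$ for $\phi$ and for $\psi$. For $x,y\in P_N$, write $x\sim y$ if $\mk_x(\tau)=\mk_y(\tau)$ for all large places $\qq$ and all $\tau\in I_\qq$. This is a $G$-invariant equivalence relation.

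\begin{MatchLem}
Let $\phi$ and $\psi$ be as in Theorem~\ref{Thm: Main}. Then $\psi$ has degree $d$ and is not PCF, and the following hold for all sufficiently large $N$.
\begin{enumerate}
\item Each equivalence class in $P_N$ contains at most $2d-2$ points of each map.
\item For each $\gamma\in G$ there is a bijection $\theta$, from the $\gamma$-fixed points of period $N$ for $\phi$ to those for $\psi$, such that $\theta\circ\phi=\psi\circ\theta$ and $\mk_x(\gamma)=\mk_{\theta(x)}(\gamma)$ for all $x$, and such that $x\sim\theta(x)$ whenever $\gamma$ acts trivially on $T(x)$.
\end{enumerate}
\end{MatchLem}

We prove this in \S\ref{Sec: Matching}. In \S\ref{Sec: Wild} we apply it to periodic points that are wildly ramified at a given place, and obtain multiplicative relations between multipliers of $\phi$ and of $\psi$. In \S\ref{Sec: Curve} we show that these relations force the existence of a periodic curve for $(\phi,\psi)$. We compare the two degrees of this curve in \S\ref{Sec: Main Proof}, which proves Theorem~\ref{Thm: Main}. Theorem~\ref{Thm: Conjugacy} and Corollary~\ref{Cor: Finite} are proved in \S\ref{Sec: Conjugacy}, and \S\ref{Sec: Examples} contains examples. The hypotheses of Theorem~\ref{Thm: Main} are in force in \S\S\ref{Sec: Matching}--\ref{Sec: Main Proof}.

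\section{Proof of the Matching Lemma}\label{Sec: Matching}

We use indistinguishability only through the following consequence.

\begin{lemma}\label{Lem: Chebotarev}
Let $\gamma\in G$, $N\geq1$, and $k\geq0$. There is a bijection, conjugating $\phi$ to $\psi$, from the $\gamma$-fixed solutions of $\phi^{k+N}(x)=\phi^k(x)$ to the $\gamma$-fixed solutions of $\psi^{k+N}(y)=\psi^k(y)$.
\end{lemma}

\begin{proof}
For all but finitely many $v$, reduction identifies the solutions over $\Kb$ with the solutions over $\overline{\FF}_v$, compatibly with the maps and with Frobenius. By the Chebotarev density theorem, the primes at which some Frobenius element acts as $\gamma$ on both solution sets have positive density. So the graphs are isomorphic at one of these primes, and an isomorphism of graphs preserves the equation.
\end{proof}

Taking $\gamma=1$ and counting preimages shows that $\deg\psi=d$. Choose $N_0$ so that, for both maps and every $N>N_0$, cycles of length $N$ exist, are repelling, and meet no critical orbit. This is possible because a rational function has cycles of every large length and only finitely many nonrepelling cycles. We prove the Matching Lemma for $N>N_0$.

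For $x\in P_N$, the root of $T(x)$ has $d-1$ children and every other vertex has $d$. So knowing $\mk_x(\gamma)$ up to a given depth is equivalent to knowing the number of $\gamma$-fixed vertices at each level up to that depth. The vertices moved by $\gamma$ are the marks and their descendants. In the rest of this section, a vertex is a vertex of one of the trees $T(x)$ with $x\in P_N$.

\begin{lemma}\label{Lem: Few marks}
Fix $k\geq1$, let $\qq$ be a large place, and let $\tau\in I_\qq$. Then $\tau$ fixes all vertices of depth at most $k$, and each mark of $\tau$ reduces to a critical point modulo $\qq$. The marks lie in at most $2d-2$ trees of each map, and their number is at most a constant $C_0$ depending only on $d$.
\end{lemma}

\begin{proof}
Consider $\phi$. We may assume that it has good separable reduction $\bar\phi$ and that its vertices of depth at most $k$ have distinct reductions. These vertices are then fixed by $\tau$. Vertices of depth one do not reduce to periodic points, so the reduction of any vertex determines its root and its depth.

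If $w$ is a mark, then $w$ and $\tau w$ are distinct points with the same image and the same reduction. Hence $\bar w$ is one of the at most $2d-2$ critical points of $\bar\phi$. If $w$ has depth $j$, then the number of vertices reducing to $\bar w$ is at most the local degree of $\bar\phi^j$ at $\bar w$. The path from $\bar w$ to the cycle meets no point twice, so this degree is at most $2^{2d-2}$.
\end{proof}

Bridy, Ingram, Jones, Juul, Levy, Manes, Rubinstein-Salzedo, and Silverman \cite{BIJ} proved that the field generated by an infinite backward orbit of a rational function over a number field is ramified at infinitely many primes if and only if the function is not PCF. Apply this to a vertex of depth one. We find that for each point $x$ of period $N$ for $\phi$,
\begin{equation}\label{Eq: Ramified}
\text{$I_\qq$ acts nontrivially on $T(x)$ for arbitrarily large places $\qq$.}
\end{equation}
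If $\psi$ were PCF, then inertia at large places would fix all of its vertices, contrary to Lemma~\ref{Lem: Chebotarev}. So $\psi$ is not PCF, and \eqref{Eq: Ramified} holds for every $x\in P_N$. An inertia element at a large place that has a mark in $T(x)$ has one in $T(y)$ for every $y\sim x$. Part (1) now follows from Lemma~\ref{Lem: Few marks}.

For part (2), we multiply $\gamma$ by an element whose marks separate all of the equivalence classes at once. List the inequivalent pairs in $P_N$ as $(x_1,y_1),\dots,(x_r,y_r)$, and let $H\subset G$ be the open subgroup fixing $P_N$ pointwise. Vertices have bounded height, so by Northcott's theorem only finitely many have an $H$-orbit of size at most $rC_0^2$. Choose $k_0$ larger than all of their depths. We also take $k_0$ so large that, if $\gamma$ fixes a tree pointwise up to depth $k_0$, then it fixes the whole tree pointwise.

We construct $\tau_1,\dots,\tau_r\in H$ and integers $k_0<k_1<\dots<k_r$ such that
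\begin{itemize}
\item $\mk_{x_i}(\tau_i)\neq\mk_{y_i}(\tau_i)$;
\item $\tau_i$ has at most $C_0$ marks, all with depth in $(k_{i-1},k_i]$; and
\item no vertex is moved by two of the $\tau_i$.
\end{itemize}
At the $i$-th step, the definition of $\sim$ and Lemma~\ref{Lem: Few marks} provide $\tau_i$ and $k_i$ with the first two properties. These are unchanged if we conjugate $\tau_i$ by $h\in H$, which replaces each mark $w$ by $hw$. Let $w'$ be a mark of an earlier $\tau_j$. For Haar-random $h$, the ancestor of $hw$ at the depth of $w'$ is uniformly distributed on an $H$-orbit. It therefore equals $w'$ with probability at most $1/\#(Hw')<1/(rC_0^2)$. There are at most $rC_0^2$ pairs $(w,w')$, so some conjugate of $\tau_i$ has the third property.

The marks of $\tau=\tau_1\cdots\tau_r$ are exactly the marks of its factors. Since the factors have their marks in disjoint ranges of depths, $\mk_x(\tau)$ determines every $\mk_x(\tau_i)$. Hence $\mk_x(\tau)=\mk_y(\tau)$ implies $x\sim y$.

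Apply Lemma~\ref{Lem: Chebotarev} to $\gamma\tau$ with $k=k_r$, and let $\theta$ be the resulting bijection on points of period $N$. As $\tau$ acts trivially up to depth $k_0$, the sequences $\mk_x(\gamma)$ and $\mk_{\theta(x)}(\gamma)$ agree up to depth $k_0$. If $\gamma$ acts trivially on $T(x)$, then by the choice of $k_0$ it acts trivially on $T(\theta(x))$. In that case $\gamma\tau$ acts as $\tau$ on both trees, so $\mk_x(\tau)=\mk_{\theta(x)}(\tau)$ and $x\sim\theta(x)$. Finally, there are only finitely many possibilities for $\theta$, so one of them occurs for arbitrarily large $k_0$. This proves the Matching Lemma.

\section{Wild periodic points}\label{Sec: Wild}

\subsection{Unramified Preimages}
Let $f$ be a separable rational function of degree $D\geq2$ over an algebraically closed field. For $x\in\PP^1$, put
\[
\rho_f(x)=\lim_{k\to\infty}D^{-k}\,\#\{w\in f^{-k}(x): f^k\text{ is unramified at }w\}.
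\]
The sequence is nonincreasing, and the limit is unchanged if $f$ is replaced by an iterate. Grouping the ramified preimages by the last critical point on their path to $x$ gives
\begin{equation}\label{Eq: rho}
1-\rho_f(x)=\sum_{(c,k)}e_cD^{-k}.
\end{equation}
Here $c$ is a critical point of local degree $e_c$, and $k\geq1$ is such that $f^k(c)=x$ and none of $f(c),\dots,f^{k-1}(c)$ is critical. Thus $\rho_f(x)<1$ exactly when $x$ is \textbf{postcritical}, that is, a critical value of some iterate.

If $x$ is not periodic, then the sum is finite and $\rho_f(x)\in\ZZ[1/D]$. If $x$ lies on a cycle of length $n$ containing no critical point, then
\begin{equation}\label{Eq: rho periodic}
1-\rho_f(x)=\frac{\sum_ce_cD^{-k_c}}{1-D^{-n}},\qquad
\rho_f(f(x))\equiv D^{-1}\rho_f(x)\pmod{\ZZ[1/D]},
\end{equation}
where $c$ runs over a subset of the critical points and $k_c\in\ZZ$. When $f$ and $x$ are defined over $\Kb$, we write $\rho_\pp(x)$ for $\rho_{\bar f}(\bar x)$, the bars denoting reduction modulo $\pp$. The map will be clear from the point.

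\subsection{Local Structure}
Fix a place $\pp$ of good reduction for $\phi$ and $\psi$, with residue characteristic $p>\max\{2d,N_0\}$. Assume that $p$ is unramified in $K$. Assume also that $p$ does not divide the order of any of the finitely many multipliers of $\phi$ or $\psi$ that are roots of unity.

Let $F\supset K$ be the completion of the maximal unramified extension of $\QQ_p$, and let $\OO$ be its valuation ring. We identify $I_\pp$ with $\Gal(\overline F/F)$ and give $p$ valuation~$1$. For $q\in\QQ$ and $\sigma\in I_\pp$, let $\chi_q(\sigma)\in\overline{\FF}_p^\times$ be the reduction of $\sigma(\alpha)/\alpha$, where $\alpha\in\overline F$ is any element of valuation $q$. This is a homomorphism in each of $q$ and $\sigma$.

Suppose that the reduction of a periodic point $z$ has period $n$ and multiplier $\lambda$. Then either $z$ has period $n$, or $\lambda$ is nonzero, of order $m$ say, and $z$ has period $nmp^k$ for some $k\geq0$ \cite[Thm.~2.21]{SilBook}. We call $z$ \textbf{wild} if $p\nmid n$, $m\geq2$, and $z$ has period $nmp$. The Eisenstein series in the next proof comes from Lubin's proof of Sen's theorem \cite{Lub}.

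\begin{lemma}\label{Lem: Eisenstein}
Let $\bar x$ be a point of period $n$ for $\bar\phi$, with $p\nmid n$, whose multiplier $\lambda$ has order $m\geq2$.
\begin{enumerate}
\item The wild points reducing to $\bar x$ form a single nonempty $I_\pp$-orbit. Its size $e$ depends only on the cycle of $\bar x$.
\item If $z$ is one of these points and $\sigma\in I_\pp$ satisfies $\sigma z=\phi^{nj}(z)$, then $\chi_{1/e}(\sigma)=\lambda^j$.
\item Suppose that $\gamma\in I_\pp$ fixes $z$ and that $\phi^k(w)=z$. Let $\varepsilon$ be the local degree of $\bar\phi^k$ at $\bar w$. Then $\gamma$ fixes $w$ if and only if $\chi_{1/(e\varepsilon)}(\gamma)=1$.
\end{enumerate}
The same statements hold for $\psi$.
\end{lemma}

\begin{proof}
Since $\lambda\neq1$, Hensel's lemma lifts $\bar x$ to a point of period $n$ in $\PP^1(\OO)$. Take a coordinate $t$ on the residue disk centered at this point, and write $g=\phi^{nm}\in t\OO[[t]]$. The quotient
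\[
Q(t)=\frac{g^p(t)-t}{g(t)-t}
\]
lies in $\OO[[t]]$. It is nonzero modulo $p$ because no iterate of $\bar\phi$ is the identity. At a fixed point of $g$ with multiplier $\omega$, it takes the value $1+\omega+\dots+\omega^{p-1}$. This is nonzero by our assumption on $p$, so the zeros of $Q$ in the disk are exactly the wild points.

At $t=0$ we have $\omega\equiv1\pmod p$, so $Q(0)$ has valuation~$1$. The Weierstrass polynomial of $Q$ is therefore Eisenstein, and its roots form one orbit. As $z$ and $\phi(z)$ generate the same field, this proves (1). Moreover $t(z)$ has valuation $1/e$, which gives (2).

We have $e\geq2$, since $\phi^n(z)\neq z$. In a coordinate $u$ centered at a lift of $\bar w$ to $\PP^1(\OO)$, the function $t\circ\phi^k$ is a series in $\OO[[u]]$ of Weierstrass degree $\varepsilon$ with constant term in $p\OO$. So the Weierstrass polynomial of $t\circ\phi^k-t(z)$ is Eisenstein of degree $\varepsilon$ over $F(z)$. As $p>d$, we have $p\nmid\varepsilon$. Thus $F(w)/F(z)$ is the tame cyclic extension of degree $\varepsilon$, and $\chi_{1/(e\varepsilon)}$ is a faithful character of its Galois group.
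\end{proof}

We call $(n,m,\lambda,e)$ the \textbf{data} of a wild point. Put $\Delta=(2d-2)!$.

\begin{lemma}\label{Lem: Partner}
Let $z$ be a wild point of $\phi$ with postcritical reduction and data $(n,m,\lambda,e)$, where $n,m>2d-2$. Then $\psi$ has a wild point $z'$ with postcritical reduction and data $(n',m',\lambda',e')$ such that:
\begin{enumerate}
\item $n'm'=nm$, $n'\mid\Delta n$, and $n\mid\Delta n'$;
\item there are positive integers $a,b\leq\Delta^2$ with $\lambda^{aM/n}=(\lambda')^{bM/n'}$ for every common multiple $M$ of $n$ and $n'$;
\item $e'$ divides $e$, and if $e'=e$, then $\rho_\pp(\phi^j(z))=\rho_\pp(\psi^j(z'))$ for all $j$.
\end{enumerate}
The same holds with $\phi$ and $\psi$ interchanged.
\end{lemma}

\begin{proof}
Choose $\gamma\in\Gal(\overline F/F(z))$ generating the tame quotient, so that $\chi_{1/(e\varepsilon)}(\gamma)$ has order $\varepsilon$ whenever $p\nmid\varepsilon$. By Lemma~\ref{Lem: Eisenstein}(3), $\gamma$ fixes a point $w\in\phi^{-k}(\phi^j(z))$ exactly when $\bar\phi^k$ is unramified at $\bar w$. Let
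\[
J=\{j\in\ZZ:\gamma\text{ acts nontrivially on }T(\phi^j(z))\},
\]
negative iterates being taken along the cycle. The reduced cycle contains no critical point, so $T(\phi^j(z))$ reduces onto the corresponding tree for $\bar\phi$. Hence $j\in J$ exactly when some critical orbit of $\bar\phi$ enters the reduced cycle at $\bar\phi^j(\bar z)$. So $J$ is a nonempty union of at most $2d-2$ classes modulo $n$. The conclusions are invariant under shifting $z$ and $z'$ together along their cycles, and we may assume that $0\notin J$.

Apply the Matching Lemma to $\gamma$ with $N=nmp$, and put $z'=\theta(z)$. Then $\phi^{ni}(z)\sim\psi^{ni}(z')$ for all $i\in\ZZ$. Choose $\sigma\in I_\pp$ with $\sigma z=\phi^n(z)$. Since $\sim$ is $G$-invariant,
\[
(\sigma\psi^{-n})^i(z')\sim(\sigma\phi^{-n})^i(z)=z\qquad\text{for all }i.
\]
The class of $z$ contains at most $2d-2$ points of $\psi$, and so
\begin{equation}\label{Eq: Rotation}
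\sigma^sz'=\psi^{ns}(z')\qquad\text{for some }1\leq s\leq2d-2.
\end{equation}
Reducing this equation shows that the period $n'$ of $\bar z'$ divides $ns$. In particular $p\nmid n'$. Since $z'$ has period $nmp$, the multiplier of $\bar z'$ has order $m'=nm/n'\geq m/s>1$. Thus $z'$ is wild.

The marks of $\gamma$ agree along the two cycles, so $J$ is also the set of $j$ for which $\gamma$ acts nontrivially on $T(\psi^j(z'))$. By Lemma~\ref{Lem: Eisenstein}(3) for $\psi$, the point $\bar z'$ is postcritical and $J$ is invariant under translation by $n'$. Therefore $n/\gcd(n,n')\leq2d-2$. This proves (1).

The stabilizers of $z$ and of $z'$ preserve their common class. So the degrees $u'=[F(z,z'):F(z)]$ and $u=[F(z,z'):F(z')]$ are at most $2d-2$, and they satisfy $u/e=u'/e'$. Lemma~\ref{Lem: Eisenstein}(2) and \eqref{Eq: Rotation} give
\[
\lambda^{us}=\chi_{u/e}(\sigma^s)=\chi_{u'/e'}(\sigma^s)=(\lambda')^{u'sn/n'}.
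\]
Raising to the power $M/n$ proves (2).

Since $\gamma$ fixes $z'$, we have $1=\chi_{1/e'}(\gamma)=\chi_{1/(eu')}(\gamma)^u$. Hence $u'\mid u$, and so $e'\mid e$. Suppose that $e'=e$. For both maps, the number of $\gamma$-fixed $k$-th preimages of a point of the cycle is then the number of unramified $k$-th preimages of its reduction. The former number is determined by the marks of $\gamma$ along the cycle, which proves (3).
\end{proof}

\subsection{Relations between Multipliers}
Let $x'$ and $y'$ be points of period greater than $N_0$ for $\phi$ and $\psi$, respectively. We say that $(x',y')$ is \textbf{linked} if there are arbitrarily large places $\pp$ for which
\[
\rho_\pp(x')<1\qquad\text{and}\qquad\rho_\pp(y')\equiv d^j\rho_\pp(x')\pmod{\ZZ[1/d]}\quad\text{for some }j\in\ZZ.
\]
This property is preserved by $G$. By \eqref{Eq: rho periodic}, it is also preserved by $\phi\times\mathrm{id}$ and $\mathrm{id}\times\psi$.

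Put $E=\Delta^{4d}$. From now on $n$ is a large multiple of $E^2$ and $M=En$. For a fixed point $x$ of $\phi^M$ or $\psi^M$, we write $\Lambda(x)$ for the multiplier of that iterate at $x$.

\begin{prop}\label{Prop: Multipliers}
Let $x$ be a point of period $n$ for $\phi$. There is a linked pair $(x',y')$, with both periods divisible by $n/E$ and dividing $M$, such that
\[
\Lambda(x')^{a_1}=\Lambda(x)^{b_1},\qquad\Lambda(y')^{a_2}=\Lambda(x)^{b_2}
\]
for some positive integers $a_1,b_1,a_2,b_2\leq E^2$.
\end{prop}

\begin{proof}
By \eqref{Eq: Ramified} and Lemma~\ref{Lem: Few marks}, the reduction of $x$ is postcritical at arbitrarily large places $\pp$. The multiplier of $x$ is neither zero nor a root of unity. So if $\pp$ is large, then $\bar x$ has period $n$ and its multiplier has order $m>2dE$.

Start from a wild point $z_0$ above $\bar x$ and apply Lemma~\ref{Lem: Partner} repeatedly. This gives wild points $z_0,\dots,z_{4d-4}$, alternately of $\phi$ and of $\psi$, with data $(n_i,m_i,\lambda_i,e_i)$. We have $n\mid\Delta^in_i$, $n_i\mid\Delta^in$, and $m_i\geq m/E$, so the lemma applies at each step.

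The two reduced maps have at most $4d-4$ postcritical cycles between them, so two of the $z_i$ lie above the same one. Since $e_{i+1}\mid e_i$ for all $i$, it follows that $e_i=e_{i+1}$ for some $i$. By Hensel's lemma, lift $\bar z_i$ and $\bar z_{i+1}$ to periodic points of periods $n_i$ and $n_{i+1}$. Call the lift belonging to $\phi$ by the name $x'$, and the other $y'$. Then $\rho_\pp(x')=\rho_\pp(y')<1$. Composing the relations of Lemma~\ref{Lem: Partner}(2) gives the desired equations modulo $\pp$, with exponents at most $\Delta^{8d}=E^2$.

There are only finitely many possibilities for $(x',y',a_1,b_1,a_2,b_2)$. One of them occurs for arbitrarily large $\pp$. For this choice the pair is linked and the congruences are equalities.
\end{proof}

\section{A periodic curve}\label{Sec: Curve}

Write $\Phi=(\phi,\psi)$. The degree of a curve in $\PP^1\times\PP^1$ is the sum of the degrees of its two projections, and an irreducible curve is \textbf{fibral} if one projection is constant. In this section $n\to\infty$ through multiples of $E^2$, and implied constants do not depend on $n$.

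\begin{prop}\label{Prop: Curve}
For large $n$ there is an irreducible, nonfibral, $\Phi$-periodic curve $\Gamma$ over $\Kb$, of degree at most $n$, with the following property. For every set $Z\subset\PP^1$ with $\#Z\leq n^2$, the curve $\Gamma$ contains a linked pair whose coordinates lie outside $Z$ and have periods divisible by $n/E$.
\end{prop}

The relations in Proposition~\ref{Prop: Multipliers} create a correlation of size about $1/n$ between the two coordinates of a linked pair. We will see that only a periodic curve can account for it.

\subsection{Equidistribution and Variance}
We use the following special case of a theorem of Yap \cite[Thm.~1.2]{Yap}, who also applies it to periodic points on surfaces.

\begin{thm}[Yap]\label{Thm: Yap}
Consider one of the endomorphisms $\phi$, $\psi$ of $\PP^1$, or $(\phi,\phi)$, $(\phi,\psi)$ of $\PP^1\times\PP^1$, and let $\mu$ be its complex equilibrium measure. There is a constant $C$ with the following property. For every $T\geq2$ and every smooth real function $H$ with $C^3$-norm at most $T$, there is a hypersurface $Y$ over $K$ of degree at most $T^C$ such that the average of $H$ over the $G$-orbit of any periodic point outside $Y$ is within $1/T$ of $\int H\,d\mu$.
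\end{thm}

Call a probability measure on the repelling fixed points of $\phi^M$ \textbf{diffuse} if it is $G$-invariant and its atoms have mass at most $d^{-n/2}$. We use the same term for $\psi$. Theorem~\ref{Thm: Yap} in dimension one shows that for a diffuse measure $\nu_0$ and a function $H$ of $C^3$-norm $n^{O(1)}$,
\begin{equation}\label{Eq: Diffuse}
\int H\,d\nu_0=\int H\,d\mu_\phi+O(n^{-C})\qquad\text{for every fixed }C.
\end{equation}

Let $\|\phi'\|$ be the spherical derivative, and for $t\geq2$ put
\[
\ell=\log\|\phi'\|,\qquad\ell_t=\tfrac12\log\big(\|\phi'\|^2+t^{-2}\big).
\]
Then $\ell_t=O(\log t)$, and its $C^3$-norm is $t^{O(1)}$. The measure $\mu_\phi$ has H\"older continuous potentials \cite{DS}. So for some $\alpha>0$, both $\mu_\phi\{\|\phi'\|^2\leq2/t\}$ and $\|\ell-\ell_t\|_{L^2(\mu_\phi)}$ are $O(t^{-\alpha})$.

On a repelling cycle of length at most $M$, the function $\ell$ is bounded above and has positive sum, so $\ell=O(n)$ there. Where $\|\phi'\|^2\geq1/t$, we have $|\ell-\ell_t|\leq1/t$. We bound the mass of the remaining set by applying \eqref{Eq: Diffuse} to a smooth cutoff of $t\|\phi'\|^2$. It follows that if $t$ is a sufficiently large fixed power of $n$, then
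\begin{equation}\label{Eq: Truncation}
\|\ell-\ell_t\|_{L^2}=O(n^{-4})
\end{equation}
with respect to $\mu_\phi$ and every diffuse measure. We fix such a $t$ for both $\phi$ and $\psi$.

The correlations $c_j=\Cov_{\mu_\phi}(\ell,\ell\circ\phi^j)$ decay exponentially \cite{DS,PUZ}. The sum $V=c_0+2\sum_{j\geq1}c_j$ is nonnegative, and vanishes only if $\ell$ is cohomologous to a constant in $L^2(\mu_\phi)$ \cite{PUZ}. Zdunik \cite{Zd} proved that this forces $\phi$ to be PCF with parabolic orbifold. In our case, therefore, $V>0$.

\begin{lemma}\label{Lem: Variance}
Let $\nu_0$ be a diffuse, $\phi$-invariant measure on the points of period $n$. Then the logarithm of the absolute value of the multiplier has variance $(V+o(1))n$ with respect to $\nu_0$.
\end{lemma}

\begin{proof}
The variance is $n\sum_{j\bmod n}\Cov_{\nu_0}(\ell,\ell\circ\phi^j)$. The terms for $j$ and $-j$ agree, so consider $0\leq j\leq n/2$. By \eqref{Eq: Truncation}, replacing $\ell$ by $\ell_t$ changes each term by $O(n^{-3})$.

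Apply Theorem~\ref{Thm: Yap} to $(\phi,\phi)$ and $\ell_t(x)\ell_t(y)$, with error at most $n^{-3}$. We obtain a curve $Y$ of degree $n^{O(1)}$. If $d^j>\deg Y$, then the graph of $\phi^j$ is not a component of $Y$, and by B\'ezout's theorem it meets $Y$ in $O(d^j\deg Y)$ points. For $j\leq n/3$, these points have mass at most $n^{O(1)}d^{-n/6}$ under the image of $\nu_0$ on the graph. For $n/3<j\leq n/2$ we use the bound $n^{O(1)}d^{n/2}\max_x\nu_0(x)$, which is exponentially small as soon as the atoms of $\nu_0$ are at most $d^{-2n/3}$. \emph{We add this condition to the hypotheses of the lemma}; the measure to which we apply it has atoms $O(d^{-n})$. Each term with $d^j>\deg Y$ is then $O(n^{-3})$.

If $d^j\leq\deg Y$, then $\ell_t\cdot(\ell_t\circ\phi^j)$ has $C^3$-norm $n^{O(1)}$, so the term is $c_j+O(n^{-3})$ by \eqref{Eq: Diffuse} and \eqref{Eq: Truncation}. We may enlarge $Y$ so that $\deg Y\geq n$, and summing over $j$ gives the result.
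\end{proof}

\subsection{A Measure on Linked Pairs}
We write $\ell^\phi$ and $\ell^\psi$ for the function $\ell$ attached to each map.

\begin{lemma}\label{Lem: Measure}
There is a probability measure $\nu$ on the linked pairs with periods divisible by $n/E$ and dividing $M$, such that
\begin{enumerate}
\item $\nu$ is invariant under $G$, $\phi\times\mathrm{id}$, and $\mathrm{id}\times\psi$;
\item the atoms of both marginals of $\nu$ have mass $O(nd^{-n})$; and
\item $\Cov_\nu\big(\ell^\phi(x'),\ell^\psi(y')\big)\gg1/n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S$ consist of the primes of bad reduction for $\phi$ and those of residue characteristic at most $d$. Let $X_n$ be the set of points of period $n$ whose multiplier vanishes modulo some place not above $S$. We first show that $\#X_n\gg d^n$.

Let $c$ be a critical point with infinite orbit. For $x\neq c$, choose a number field $L\supset K(x,c)$ and put
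\[
N(x)=\frac1{[L:\QQ]}\sum_w-[L_w:\QQ_w]\log\delta_w(x,c),
\]
where $w$ runs over the primes of $L$ not above $S$ and $\delta_w$ is the chordal distance. The same sum over all absolute values has nonnegative terms and equals $h(x)+O(1)$. So $N$ is bounded on periodic points.

Silverman \cite[Thm.~E]{SilInt} proved that $-\log\delta_w(\phi^n(P),Q)=o(d^n)$ at each absolute value $w$, provided that $P$ has infinite forward orbit and $Q$ has infinite backward orbit. Taking $P=Q=c$ gives $N(\phi^n(c))\gg d^n$. By Gauss's lemma, $N(\phi^n(c))=\sum N(x)$, where $x$ runs over the fixed points of $\phi^n$ with multiplicity. If $N(x)>0$, then the multiplier of $x$ vanishes modulo a place not above $S$, and in particular $x$ is a simple fixed point. Discarding the $O(d^{n/2})$ points of smaller period gives $\#X_n\gg d^n$.

Fix exponents $a_1,b_1,a_2,b_2$ for which the set $X$ of points of $X_n$ satisfying Proposition~\ref{Prop: Multipliers} with these exponents has size $\gg d^n$. It is stable under $G$ and $\phi$. Choose $x\in X$ uniformly, and then choose $(x',y')$ uniformly among the pairs that satisfy the proposition for $x$ with these exponents. Let $\nu$ be the law of $(x',y')$. Property (1) is clear.

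Either coordinate of the pair determines a fixed power of $\Lambda(x)$, and hence the set of places at which the multiplier of $x$ vanishes. Pick one that is not above $S$. The cycle of $x$ meets the residue disk of a periodic critical point of $\bar\phi$. The first return map contracts this disk, so the disk contains only one periodic point. There are thus at most $(2d-2)n$ possibilities for $x$, which proves (2).

Finally, (1) gives
\[
M^2\Cov_\nu\big(\ell^\phi(x'),\ell^\psi(y')\big)
=\Cov\big(\log|\Lambda(x')|,\log|\Lambda(y')|\big)
=\frac{b_1b_2}{a_1a_2}\Var\big(\log|\Lambda(x)|\big).
\]
The uniform measure on $X$ has atoms $O(d^{-n})$, so the right side is $\gg n$ by Lemma~\ref{Lem: Variance}.
\end{proof}

\begin{lemma}\label{Lem: Saturation}
Let $Y$ be a curve of degree $n^{O(1)}$ with no fibral component. The set $\Sigma$ of points in the support of $\nu$ whose $\Phi$-orbit meets $Y$ has $\nu(\Sigma)=O((\log n)/n)$.
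\end{lemma}

\begin{proof}
Put $L=\lfloor n/10\rfloor$ and $Y_{i,j}=(\phi^i,\psi^j)^{-1}(Y)$ for $0\leq i,j<2L$. Applying $(\phi^i,\psi^j)$ to an irreducible nonfibral curve multiplies the ratio of the degrees of its projections by $d^{i-j}$. So if $Y_{i,j}$ and $Y_{i',j'}$ share a component, then $(j-i)-(j'-i')=O(\log n)$. If they do not, then they meet in at most $n^{O(1)}d^{4L}$ points. By Lemma~\ref{Lem: Measure}(2), all of these finite intersections together have exponentially small mass.

For $0\leq s<L$, put $\Sigma_s=\bigcup_{0\leq i<L}Y_{i,i+s}$. These sets have equal mass by Lemma~\ref{Lem: Measure}(1). A point outside the finite intersections lies in $O(\log n)$ of them. Hence $L\,\nu(\Sigma_0)=O(\log n)$. Since $\Phi^M$ is the identity on the support of $\nu$, the set $\Sigma$ is covered by $\lceil M/L\rceil=O(1)$ sets of the form $\Phi^{-kL}(\Sigma_0)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop: Curve}]
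For $u\geq2$, put
\[
H_u(x,y)=\Big(\ell_u^\phi(x)-\int\ell_u^\phi\,d\mu_\phi\Big)\Big(\ell_u^\psi(y)-\int\ell_u^\psi\,d\mu_\psi\Big).
\]
This function is $O(\log^2u)$, and it has integral zero against the equilibrium measure $\mu_\phi\times\mu_\psi$ of $\Phi$. The marginals of $\nu$ are diffuse. By \eqref{Eq: Diffuse}, \eqref{Eq: Truncation}, and Lemma~\ref{Lem: Measure}(3), we have $\int H_t\,d\nu\gg1/n$.

Apply Theorem~\ref{Thm: Yap} to $H_t$ with error at most $n^{-3}$. The resulting curve has degree $n^{O(1)}$, and its fibral components have exponentially small mass. Let $Y$ be the union of the other components, and let $\Sigma$ be as in Lemma~\ref{Lem: Saturation}. This set is invariant under $G$ and $\Phi$, and $\int_\Sigma H_t\,d\nu\gg1/n$. In particular $\nu(\Sigma)\geq n^{-2}$. So the probability measure $\nu'=\nu|_\Sigma/\nu(\Sigma)$ has diffuse marginals, and Lemma~\ref{Lem: Saturation} gives
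\[
\int H_t\,d\nu'\gg\frac1{\log n}.
\]

The correlation is now large enough to be detected by a much smaller curve. Let $u$ be a sufficiently large fixed power of $\log n$. Applying \eqref{Eq: Diffuse} to $(\ell_t-\ell_u)^2$ shows that $\|\ell_t-\ell_u\|_{L^2}=O((\log n)^{-2})$ for both marginals of $\nu'$. The $L^2$-norms of $\ell_t$ and $\ell_u$ are bounded for the same reason. Hence $\int H_u\,d\nu'\gg1/\log n$.

Apply Theorem~\ref{Thm: Yap} to $H_u$ with error at most $(\log n)^{-2}$. We obtain a curve of degree $(\log n)^{O(1)}$, and its $\nu'$-mass must be at least $(\log n)^{-2}$. Some component $\Gamma$ has mass $\delta\geq(\log n)^{-O(1)}$. It is not fibral, because the marginals are diffuse.

Among the sets $\Phi^{-i}(\Gamma)$ with $0\leq i<\lceil2/\delta\rceil$, two have an intersection of mass $\gg\delta^2$. So for some $1\leq r\leq2/\delta$, the set $\Gamma\cap\Phi^{-r}(\Gamma)$ has $\gg\delta^2d^{n/2}$ points. This exceeds the B\'ezout bound $d^r(\deg\Gamma)^2=d^{o(n)}$. Therefore $\Phi^r(\Gamma)=\Gamma$. The pairs with a coordinate in $Z$ have $\nu'$-mass at most $2n^2d^{-n/2}<\delta$, which proves the last assertion.
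\end{proof}

\section{Proof of Theorem~\ref{Thm: Main}}\label{Sec: Main Proof}

It remains to compare the degrees of the two projections of $\Gamma$. We first factor a semiconjugacy into two parts, as in Pakovich's work \cite{PakSemi}.

\subsection{Semiconjugacies}\label{Sec: Semi}
Suppose that $A\circ\eta=f\circ A$, where $A,\eta,f\in\Kb(z)$ are nonconstant and $D=\deg f\geq2$. The fields $\Kb(A,\eta^k)$ decrease with $k$ and contain $\Kb(A)$. By L\"uroth's theorem they equal $\Kb(A_0)$ for some $A_0\in\Kb(z)$ and all $k\geq k_0$. This field is stable under precomposition with $\eta$. So there are rational functions $A_1$, $A^*$, and $\eta_0$ with
\[
A=A_1\circ A_0,\qquad\eta^{k_0}=A^*\circ A_0,\qquad A_0\circ\eta=\eta_0\circ A_0,\qquad A_1\circ\eta_0=f\circ A_1.
\]
Since $\Kb(A,A_0\circ\eta^k)\supset\Kb(A,\eta^{k+k_0})=\Kb(A_0)$, we have $\Kb(A_1,\eta_0^k)=\Kb(z)$ for all $k$. Thus $A_1$ maps a general fiber of $\eta_0^k$ bijectively onto a fiber of $f^k$. By continuity, we have the equality of divisors
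\begin{equation}\label{Eq: Cartesian}
(A_1)_*(\eta_0^k)^*[u]=(f^k)^*[A_1(u)]\qquad\text{for all }u\in\PP^1.
\end{equation}
It remains valid modulo every place at which the maps have good reduction.

\begin{lemma}\label{Lem: Semi}
Let $u$ be a periodic point of $\eta$.
\begin{enumerate}
\item If $A(u)$ is not a critical value of $A$, then $(\deg A_0)\,\rho_\pp(A(u))\equiv\rho_\pp(u)\pmod{\ZZ[1/D]}$ for all large $\pp$.
\item If $A(u)$ is not postcritical for $f$, then the backward orbits of $u$ and $A(u)$ generate the same extension of some number field.
\item All but finitely many periodic points of $f$ have exactly $\deg A_1$ periodic preimages under $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $u_0=A_0(u)$ and $x=A(u)$. For (1) we work modulo $\pp$. Count the simple preimages of $x$ under $A_1\circ\eta_0^k=f^k\circ A_1$ in both ways. The critical points of $A_1$ cause an error that is bounded in $k$, so
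\[
\sum_{A_1(w)=x}\rho_{\eta_0}(w)=(\deg A_1)\,\rho_f(x).
\]
By \eqref{Eq: Cartesian}, each term on the left is at least $\rho_f(x)$. Hence $\rho_{\eta_0}(u_0)=\rho_f(x)$. The same count for $A_0$ gives
\[
\sum_{A_0(w)=u_0}\rho_\eta(w)=(\deg A_0)\,\rho_{\eta_0}(u_0).
\]
Each $w\neq u$ in this sum satisfies $\eta^{k_0}(w)=\eta^{k_0}(u)$. It is therefore not periodic, and $\rho_\eta(w)\in\ZZ[1/D]$. This proves (1).

For (2), work over a field of definition of $u$ and of all the maps. The function $A_0$ maps the backward orbit of $u$ onto that of $u_0$, and $A^*$ maps the latter onto the former. By \eqref{Eq: Cartesian}, $A_1$ gives a Galois-equivariant bijection $\eta_0^{-k}(u_0)\to f^{-k}(x)$ for every $k$.

For (3), note that $A_0$ is injective on periodic points, since $\eta^{k_0}$ factors through it. It is also surjective on periodic points, since the preimage of a cycle is a finite forward invariant set. The map $(A_1,\eta_0)$ is injective outside a finite set. So for all but finitely many cycles of $f$, the function $\eta_0$ permutes the preimage of the cycle under $A_1$, and $A_1$ is unramified there.
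\end{proof}

\subsection{Sparse Expansions}

\begin{lemma}\label{Lem: Digits}
Let $N$ be a sufficiently large multiple of $\Delta$, and let $a,b\leq N^2$ be positive integers. Let $s=\sum_{i=1}^qe_id^{k_i}$, where $1\leq q\leq2d-2$, $1\leq e_i\leq d$, and $k_i\in\ZZ/N\ZZ$. If $(a-bd^j)s\equiv0\pmod{d^N-1}$ for some $j$, then $a/b$ is an integral power of $d$.
\end{lemma}

\begin{proof}
Consider the $2q$ exponents $k_i$ and $k_i+j$ on the circle $\RR/N\ZZ$. Put $L_0=\lceil\log_d(4d^2N^2)\rceil$. There are fewer than $8d^2$ pairs of exponents. So we may choose $L=3^hL_0$ with $h\leq8d^2$ such that no two exponents have distance in $(L,3L]$. Note that $L=O(\log N)$.

Having distance at most $L$ is now an equivalence relation on the exponents, and each class lies in an arc of length $L$. The terms of $(a-bd^j)s$ in one class add up to $cd^k$, where $k$ is the first exponent of the class and $|c|<d^{2L}$. These first exponents are more than $3L$ apart. After multiplying by a power of $d$, we may represent them all in $[0,N-3L]$. The total then has absolute value less than $d^N-1$, so it is zero. Its highest nonzero term would outweigh the others, so every $c$ is zero.

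In particular, each class contains exponents of both kinds. The exponents $k_i$ and the exponents $k_i+j$ induce the same partition of $\{1,\dots,q\}$, into $w$ blocks say. For a block $P$, lift its exponents $k_i$ to an interval of length $L$ and put
\[
\xi_P=\log_d\sum_{i\in P}e_id^{k_i}\in\RR/N\ZZ.
\]
The vanishing just proved says that $\xi_{\pi(P)}+\log_da=\xi_P+\log_db+j$ for some permutation $\pi$ of the blocks. Summing over $P$ gives $w(\log_d(a/b)-j)\in N\ZZ$. Since $w\leq 2d-2$ divides $N$, the number $\log_d(a/b)$ is an integer.
\end{proof}

\subsection{Comparison of Degrees}\label{Sec: Comparison}
Take $n$ large, and let $\Gamma$ be given by Proposition~\ref{Prop: Curve}, with $\Phi^r(\Gamma)=\Gamma$. Let $A$ and $B$ be the two projections from the normalization of $\Gamma$, and let $\eta$ be the self-map of the normalization induced by $\Phi^r$. Then $A\circ\eta=\phi^r\circ A$ and $B\circ\eta=\psi^r\circ B$.

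Since $\deg\eta=d^r\geq2$, the normalization has genus at most one. In genus one, $\eta$ would be unramified. Every critical value of every $\phi^{rk}$ would then be a critical value of $A$, and $\phi$ would be PCF. So the normalization is $\PP^1$. Factor $A=A_1\circ A_0$ and $B=B_1\circ B_0$ as in \S\ref{Sec: Semi}.

We first compare $a=\deg A_0$ and $b=\deg B_0$. Choose a linked pair $(x',y')\in\Gamma$ as in Proposition~\ref{Prop: Curve} whose coordinates are not critical values of $A$ or $B$. The finite fiber above it in the normalization contains a periodic point $u$ of $\eta$. For large $\pp$, Lemma~\ref{Lem: Semi}(1) gives
\[
a\,\rho_\pp(x')\equiv\rho_\pp(u)\equiv b\,\rho_\pp(y')\pmod{\ZZ[1/d]}.
\]
As the pair is linked, we may choose $\pp$ so that $\rho_\pp(x')<1$ and $(a-bd^j)\rho_\pp(x')\in\ZZ[1/d]$ for some $j$. Let $N$ be the period of $x'$. It is a multiple of $n/E$, hence of $\Delta$, and $a,b\leq n\leq N^2$. By \eqref{Eq: rho periodic}, the hypotheses of Lemma~\ref{Lem: Digits} are satisfied. So $a/b$ is an integral power of $d$.

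Next we show that
\begin{equation}\label{Eq: Primitive}
\deg A_1=\deg B_1.
\end{equation}
Consider the points of period greater than $N_0$ for $\phi$ and for $\psi$. Place two of them in the same \emph{cluster} if, for all large $\qq$, the group $I_\qq$ acts trivially on the backward orbit of one exactly when it does so for the other. By \eqref{Eq: Ramified} and Lemma~\ref{Lem: Few marks}, any finite set of cycles in a cluster is simultaneously postcritical modulo arbitrarily large places. A cluster therefore contains at most $2d-2$ cycles of each map, and there are infinitely many clusters.

The Matching Lemma with $\gamma=1$ gives $\phi^j(x)\sim\psi^j(\theta(x))$ for all $j$, so $x$ and $\theta(x)$ lie in the same cluster. Hence each cluster contains equally many points of $\phi$ and of $\psi$.

The field generated by a backward orbit does not change when the map is replaced by an iterate. By Lemma~\ref{Lem: Semi}(2), the points $A(u)$ and $B(u)$ thus lie in a common cluster for all but finitely many periodic points $u$ of $\eta$. Choose a cluster that avoids the images of the exceptional $u$, as well as the exceptions in Lemma~\ref{Lem: Semi}(3). Counting the periodic points of $\eta$ above it, first through $A$ and then through $B$, proves \eqref{Eq: Primitive}.

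It follows that $\deg A/\deg B=d^k$ for some $k\in\ZZ$. Replace $B$ by $\psi^k\circ B$ if $k\geq0$, and $A$ by $\phi^{-k}\circ A$ if $k<0$. This completes the proof of Theorem~\ref{Thm: Main}.

\section{Conjugacy and finiteness}\label{Sec: Conjugacy}

If $\Aut_\phi(\Kb)$ is trivial, then $\Conj_{\phi,\psi}(\Kb)$ has at most one element, and such an element is fixed by $G$. So in Theorem~\ref{Thm: Conjugacy} it is enough to find a conjugacy over $\Kb$.

\begin{proof}[Proof of Theorem~\ref{Thm: Conjugacy}(1)]
By Lemma~\ref{Lem: Chebotarev}, $\psi$ has a fixed point with no other preimage. After conjugating, we may assume that $\psi$ is a polynomial. Let $A,B,\eta,r$ be as in Theorem~\ref{Thm: Main}, and put $k=\deg A=\deg B$. The finite sets $A^{-1}(\infty)$ and $B^{-1}(\infty)$ are totally invariant under $\eta$. Since $\phi$ is not PCF, $\eta$ is not conjugate to a power map. So both sets consist of the same single point, and we may assume that $\eta$, $A$, and $B$ are polynomials.

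Let $\beta_f$ denote a B\"ottcher coordinate of a polynomial $f$ at infinity. The germ $\beta_\phi\circ A\circ\beta_\eta^{-1}$ commutes with $z^{d^r}$, so it is a root of unity times $z^k$. The same holds for $\beta_\psi\circ B\circ\beta_\eta^{-1}$. Thus $A$ and $B$ have the same fibers near infinity, and $B=\alpha\circ A$ for an affine map $\alpha$. This map conjugates $\phi^r$ to $\psi^r$.

We may now assume that $\psi^r=\phi^r$ and that $\phi$ is monic and centered, so that $\beta_\phi(z)=z+O(1/z)$. The coordinates $\beta_\phi$ and $\beta_\psi$ differ by a root of unity. Hence $\beta_\phi\circ\psi=\zeta\,\beta_\phi\circ\phi$ for a root of unity $\zeta$. Comparing fibers again gives $\psi=s\circ\phi$, with $s$ affine and $\beta_\phi\circ s=\zeta\beta_\phi$. The normalization of $\beta_\phi$ forces $s(z)=\zeta z$.

It follows that $\phi(\omega z)=\omega^d\phi(z)$ for every $\omega\in\langle\zeta\rangle$. If $\Aut_\phi(\Kb)$ is trivial, then $\omega\mapsto\omega^{1-d}$ is injective on $\langle\zeta\rangle$, and therefore surjective. Writing $\zeta=\omega^{1-d}$, we obtain $\psi(z)=\omega\phi(\omega^{-1}z)$.
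\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm: Conjugacy}(2)]
Pakovich \cite{PakGen} proved that the functions $\phi$ in a nonempty Zariski open subset of $\Rat_d(\CC)$ have the following two properties for all $k\geq1$.
\begin{itemize}
\item If $\phi^k=X\circ Y$, then $X=\phi^i\circ s$ and $Y=s^{-1}\circ\phi^{k-i}$ for some $i$ and some $s$ of degree one. In particular, $Y\circ X$ is conjugate to $\phi^k$.
\item If $f^k=\phi^k$ for a rational function $f$, then $f=\phi$.
\end{itemize}
Let $U_d$ be the nonempty open subset on which, in addition, $\Aut_\phi(\CC)$ is trivial, the critical points $c$ are simple, and the points $\phi^k(c)$ with $1\leq k\leq4$ are all distinct. For $\phi\in U_d$, the sum \eqref{Eq: rho} has at most one term with $k\leq4$, and the other terms contribute at most $4d^{-4}$. So $\rho_\phi(x)>0$ unless $d=2$ and $x$ is a critical value.

Let $A$ and $B$ be the projections in \S\ref{Sec: Comparison}. By \eqref{Eq: Cartesian}, the normalized pullback of the cover $A_1$ along $\phi^{rk}$ is again $A_1$. So the finite set of critical values of $A_1$ is forward invariant under $\phi^r$, and it contains all unramified iterated preimages of its points. Its points are therefore preperiodic and have $\rho_\phi=0$. If $\deg A_1>1$, then there are at least two of them. This forces $d=2$ and makes both critical values of $\phi$ preperiodic, a contradiction. So $\deg A_1=1$, and $\deg B_1=1$ by \eqref{Eq: Primitive}.

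For large $k$ we may now write $\eta^k=A^*\circ A=B^*\circ B$. Then $\phi^{rk}=A\circ A^*$ and $\psi^{rk}=B\circ B^*$. By the first property, $\eta^k$ is conjugate to $\phi^{rk}$, and by the same property so is $\psi^{rk}$. By the second, $\psi$ is conjugate to $\phi$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor: Finite}]
Write $R_f$ for the ramification divisor of $f$ and $h_{\mathrm{crit}}(f)=\hat h_f(R_f)$ for its critical height. We have $h_{\mathrm{crit}}(f^r)=r\,h_{\mathrm{crit}}(f)$. If $A\circ\eta=f\circ A$, then $\hat h_f\circ A=(\deg A)\hat h_\eta$, and applying $\hat h_\eta$ to
\[
R_\eta+\eta^*R_A=R_A+A^*R_f
\]
gives $h_{\mathrm{crit}}(\eta)=h_{\mathrm{crit}}(f)$.

Let $\psi$ be indistinguishable from $\phi$. The two functions have the same degree, by Lemma~\ref{Lem: Chebotarev}. If one of them is not PCF, then Theorem~\ref{Thm: Main} shows that they have the same critical height. Otherwise both critical heights are zero. Ingram \cite{Ing} proved that, away from the flexible Latt\`es locus, the critical height is commensurate with an ample height on the moduli space of rational functions of degree $d$. Northcott's theorem finishes the proof.
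\end{proof}

\section{Examples}\label{Sec: Examples}

\subsection{Quadratic Polynomials}
If $c\neq c'$ are rational numbers, then the graphs of $z^2+c$ and $z^2+c'$ differ at a set of primes of positive lower density. Indeed, for $c\notin\{0,-1,-2\}$ the polynomial $z^2+c$ is not PCF and has trivial automorphism group, so Theorem~\ref{Thm: Conjugacy} applies. The three remaining maps are separated from each other by Lemma~\ref{Lem: Chebotarev}. Their finite critical values, which are recognized by having only one preimage, are respectively fixed, of period two, and not periodic.

\subsection{Cycles Are Not Enough}
Put $f(z)=z^2+1$ and $g(z)=z^2$, and let
\[
\phi=f\circ g=z^4+1,\qquad\psi=g\circ f=(z^2+1)^2.
\]
Over every field, $g$ maps the periodic points of $\phi$ bijectively to those of $\psi$. So the two maps have the same cycle structure modulo every prime. They are not conjugate, since they have different numbers of critical points. Theorem~\ref{Thm: Conjugacy} applies to $\phi$, and so it would be false if functional graphs were replaced by their cycles.

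\subsection{Latt\`es Maps}
Let $K$ be the Hilbert class field of $\QQ(\sqrt{-5})$. Let $\mathcal E/K$ be an elliptic curve with complex multiplication by $\ZZ[\sqrt{-5}]$, and put $\mathcal E'=\mathcal E/\mathcal E[\mathfrak a]$, where $\mathfrak a=(2,1+\sqrt{-5})$. The module $\Hom(\mathcal E,\mathcal E')$ is invertible, and for each prime $l$ it contains a $K$-isogeny of degree prime to $l$. Using these on the primary components gives a Frobenius-equivariant isomorphism $\mathcal E(\overline{\FF}_v)\to\mathcal E'(\overline{\FF}_v)$ at every prime of good reduction. The Latt\`es maps $\phi$ and $\psi$ induced by doubling on $\mathcal E/\{\pm1\}$ and $\mathcal E'/\{\pm1\}$ are therefore indistinguishable.

A nonfibral periodic curve for $(\phi,\psi)$ is the image of a translate of an elliptic subgroup of $\mathcal E\times\mathcal E'$. The ratio of the degrees of its projections is the degree of a nonzero element of $\Hom(\mathcal E,\mathcal E')\otimes\QQ$, which is twice a norm from $\QQ(\sqrt{-5})$. Since $2$ is not such a norm, the ratio is never~$1$. Thus the hypothesis that $\phi$ is not PCF cannot simply be dropped from Theorem~\ref{Thm: Main}.

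\end{document}
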